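\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title{The curvature measures of WDC sets are intrinsic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
WDC sets are sublevel sets of differences of convex functions at weakly regular values. They carry curvature measures which satisfy the kinematic formula. We prove that these measures are determined by the inner metric: every length preserving homeomorphism between open parts of two WDC sets, possibly lying in spaces of different dimensions, preserves all curvature measures. This extends Weyl's tube theorem and answers a question of Fu, Pokorn\'y and Rataj. No regularity of the homeomorphism is assumed. Instead, we show that WDC sets are locally quasiconvex and that an isometry between them is a difference of convex maps up to an arbitrarily small power loss.
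\end{abstract}

\maketitle

\section{Introduction}\label{secIntro}

Two classical theorems account for the role of the \emph{curvature measures} $\phi_0,\dots,\phi_n$ of subsets of $\R^n$. The first is the local \emph{principal kinematic formula}
\begin{equation}\label{PKF}
\int \phi_j(A\cap\vartheta K,\beta\cap\vartheta\beta')\,\mu(\dd\vartheta)=\sum_{k=j}^n\alpha_{njk}\,\phi_k(A,\beta)\,\phi_{n-k+j}(K,\beta').
\end{equation}
Here $\mu$ is the Haar measure on the group of proper rigid motions, $\beta,\beta'$ are Borel sets, and the $\alpha_{njk}$ are explicit constants. The second is \emph{Weyl's theorem} \cite{Weyl}: the curvature measures of a smooth submanifold depend only on the induced Riemannian metric. It is the higher-dimensional form of the Theorema Egregium, and it is the reason why the total curvature measures are called intrinsic volumes.

The first theorem has been carried far beyond smooth sets. Federer \cite{Federer} proved it for sets of positive reach, and Fu \cite{Fu94} for subanalytic sets. Pokorn\'y and Rataj \cite{PR} introduced the \emph{WDC sets}, which are defined by differences of convex functions, and constructed their curvature measures. This class contains the sets of positive reach and their generic finite unions, the boundaries of convex bodies and, locally, the graphs of all differences of convex maps, in any codimension. Fu, Pokorn\'y and Rataj \cite{FPR} established \eqref{PKF} for WDC sets. In another direction, Hug and Weis \cite{HW} extended \eqref{PKF} to the \emph{tensorial curvature measures} of convex bodies and polytopes.

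For singular sets, the second theorem should say that the curvature measures are determined by the inner metric, that is, by the lengths of curves. Results of this kind are due to Alexandrov \cite{Alexandrov} for two-dimensional convex surfaces and to Cheeger, M\"uller and Schrader \cite{CMS} for polyhedra. For subanalytic sets and subanalytic isometries, see \cite{Fu94,BK}. In the concluding section of \cite{FPR}, it is asked whether Weyl's theorem holds for general WDC sets. We show that it does, in all dimensions and codimensions and in local form.

Our starting point is one of the tensorial curvature measures of \cite{HW}. Let a polytope be deformed by linear maps $X_t$, where $X_0$ is the identity. By Schl\"afli's formula, the first variation of its $k$th intrinsic volume is a multiple of the contraction of $\frac{\dd}{\dd t}X_t^\top X_t$ with the total value of the measure $\phi_k^{0,0,1}$. This tensor is a weighted sum of the metric tensors of the $k$-faces, so it detects only changes of tangential lengths. An isometry $f$ gives rise to the deformation $x\mapsto(x\cos t,f(x)\sin t)$, familiar from the Kneser--Poulsen problem \cite{BC}, which changes no lengths at all.

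To use this for WDC sets, one needs curvature bounds for the graph of $f$, and obtaining them is the main difficulty. A WDC set has no one-sided curvature bound and need not be a manifold. Its definition does not even provide rectifiable curves. For convex hypersurfaces, the inner metric is related to differences of convex functions by the work of Rataj and Zaj\'i\v{c}ek \cite{RZ}, which relies on a lower curvature bound. We proceed differently. We construct nearly straight curves in WDC sets and use them to show that shortest paths stay close to their chords. It follows that $f$ can be approximated within $s^{1-\kappa}$ by differences of convex maps of size $s^{-\kappa}$, for every $\kappa>0$. This loss is harmless, since the error in the variation formula is of order $s^{1/2}$.

Several tools are taken from other work. We glue differences of convex functions by the mixing lemma of Vesel\'y and Zaj\'i\v{c}ek \cite{VZ} and smooth them by the logarithmic Laplace transform, as in \cite{BE}. We express curvature integrals through Euler characteristics of sublevel sets, in the spirit of \cite{AT}, and compare these by the interleaving argument of persistent homology \cite{CCGGO}. Persistence was applied to intrinsic volumes by Cohen-Steiner and Commaret \cite{CC}.

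Section \ref{secPre} fixes the notation. The main theorem and its consequences are stated in Section \ref{secMain}, together with two structural results on the inner metric. Section \ref{secAux} provides auxiliary results, and the proof is given in Section \ref{secProof}. Two elementary comparison lemmas are deferred to an appendix.

\section{Preliminaries}\label{secPre}

We write $B(x,r)$ for open Euclidean balls and put $B_r:=B(0,r)$. The letter $C$ denotes positive constants which may change from one occurrence to the next. For symmetric $n\times n$ matrices, $|S|\le Q$ means $-Q\le S\le Q$. If $Q$ is positive definite and $|S|,|T|\le Q$, then conjugation by $Q^{-1/2}$ shows that
\begin{equation}\label{matrix}
|\det S|\le\det Q,\qquad |\tr(\adj(S)\,T)|\le n\det Q,
\end{equation}
where $\adj$ denotes the adjugate. If $\Psi$ is smooth, convex and $K$-Lipschitz on $B_1$, then
\begin{equation}\label{MA}
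\int_{B_1}\det\nabla^2\Psi\,\dd x=\cH^n(\nabla\Psi(B_1))\le CK^n .
\end{equation}

For $x,y\in\R^n$ we put $x_t:=(1-t)x+ty$. The \emph{Jensen gap} of a convex function $u$ is
\[
J_u(x,y;t):=(1-t)u(x)+tu(y)-u(x_t),\qquad t\in[0,1].
\]
It is concave in $t$, vanishes at both ends, and its slope is at most $2\Lip(u)|x-y|$ in absolute value. Every concave Lipschitz function $J$ on $[t_1,t_2]$ which vanishes at both ends satisfies
\begin{equation}\label{gap}
\int_{t_1}^{t_2}(J')^2\le\max J\cdot\big(J'(t_1+)-J'(t_2-)\big).
\end{equation}

Let $u$ be convex and $L$-Lipschitz on $\R^n$, and let $\eps>0$. Divide the closed ball $\overline{B_L}$ into at most $C(1+L/\eps)^n$ sets $D_i$ of diameter at most $\eps$, and choose $p_i\in D_i$. Let $u_i$ be the supremum of all affine minorants of $u$ with gradient in $D_i$, omitting $i$ if there are none. We call the $u_i$ the \emph{$\eps$-pieces} of $u$. They are convex, $u=\max_iu_i$, and $u_i-\langle p_i,\cdot\rangle$ is $\eps$-Lipschitz.

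A function is \emph{DC} if it is locally a difference of convex functions. For $F:\R^n\to\R^m$, let $\|F\|$ be the infimum of all $K$ such that each coordinate of $F$ is a difference of two convex $K$-Lipschitz functions on $\R^n$. If $u$ is convex and $K$-Lipschitz and $F_l=v_l-w_l$ with convex $v_l,w_l$, then $u\circ F+K\sum_l(v_l+w_l)$ is a supremum of convex functions. Hence
\begin{equation}\label{comp}
\|E\circ F\|\le C\|E\|\,\|F\|,
\end{equation}
where $C$ depends only on the dimensions.

We denote the Clarke differential by $\partial$ (see \cite{Clarke}). A Lipschitz function $a\ge0$ is called \emph{$c$-regular}, where $c>0$, if $|\xi|\ge c$ whenever $\xi\in\partial a(x)$ and $a(x)>0$. A closed set $A\subset\R^n$ is \emph{locally WDC} if, near each of its points, it is the zero set of a $c$-regular DC function $a\geq 0$ for some $c$. Such a function is called an \emph{aura}. All WDC sets in the sense of \cite{PR,FPR} have this property. When we work near $0\in A$, we write
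\[
a=g^+-g^-,\qquad g:=g^++g^-,
\]
with convex Lipschitz functions $g^\pm$ on $\R^n$. We may assume that $a\ge0$ on $\R^n$ and that $a$ is a $c$-regular aura for $A$ on a ball $B_{r_0}$ with $r_0\le 1/2$. If $x,y\in A\cap B_{r_0}$, then
\begin{equation}\label{chord}
a(x_t)=J_{g^-}(x,y;t)-J_{g^+}(x,y;t)\le J_g(x,y;t).
\end{equation}

We recall the construction of the curvature measures; see \cite{Fu94,PR} and \cite[Sect.~2]{FPR}. A DC function $a$ has a \emph{differential cycle} $\mathbb D(a)$. This is the unique closed Lagrangian integral current in $\R^n\times\R^n$ which completes the graph of $\nabla a$; uniqueness is due to Fu \cite{Fu89}. For an aura, the part of $\mathbb D(a)$ in $B_{r_0}\times B_c$ is the sum of $A\times\{0\}$ and the cone over a cycle in $\R^n\times\mathbb S^{n-1}$. The latter is the \emph{normal cycle} of $A$, and it is independent of $a$. The curvature measures $\phi_k(A,\cdot)$ are the signed Radon measures on $A$ given by the Steiner formula. This means that the integral of $F(x,|\xi|)\bigwedge_i\dd(x_i+\xi_i)$ over $A\times\{0\}$ and the full cone equals the right side of \eqref{Steiner} below. In particular, $\phi_n(A,\cdot)$ is the Lebesgue measure on $A$. We put $\phi_k(A,\cdot):=0$ for $k>n$.

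Let $a_\delta$ and $g_\delta$ be standard mollifications. Since $|\nabla^2a_\delta|\le\nabla^2g_\delta$, all minors of $\nabla^2a_\delta$ are bounded by $\det(I+\nabla^2g_\delta)$. By \eqref{MA}, the graphs of $\nabla a_\delta$ over $B_{r_0}$ have bounded mass. By compactness and uniqueness they converge to $\mathbb D(a)$. Applying this to $\lambda a$ with $\lambda>0$, we obtain
\begin{equation}\label{Steiner}
\lim_{\delta\to0}\int F(x,|\lambda\nabla a_\delta|)\det(I+\lambda\nabla^2a_\delta)\,\dd x
=\sum_{k=0}^n\int\int_{\R^{n-k}}F(x,|w|)\,\dd w\,\phi_k(A,\dd x)
\end{equation}
for continuous $F$ with compact support in $B_{r_0}\times[0,\lambda c)$. This is the only property of the curvature measures that enters the proof of the main theorem.

Finally, the \emph{inner distance} $d_A(x,y)$ is the infimum of the lengths of curves in $A$ from $x$ to $y$. If it is finite, it is attained. Shortest paths are always parametrized on $[0,1]$ with constant speed.

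\section{The main results}\label{secMain}

\begin{Theorem}\label{ThmMain}
Let $A\subset\R^n$ and $\tilde A\subset\R^m$ be locally WDC sets. Let $f:U\to\tilde U$ be a homeomorphism between relatively open subsets of $A$ and $\tilde A$ which preserves the lengths of curves. Then
\[
\phi_k(\tilde A,f(\beta))=\phi_k(A,\beta)
\]
for all $k\in\N_0$ and all Borel sets $\beta$ with compact closure in $U$.
\end{Theorem}

By Theorem \ref{ThmCurves} below, every bijection $A\to\tilde A$ which preserves inner distances is a homeomorphism, and it preserves lengths. Hence Theorem \ref{ThmMain} applies to all isometries of the inner metrics. Since the statement is local, it also defines curvature measures on every length space which is locally isometric to WDC sets.

Combining Theorem \ref{ThmMain} with the kinematic formula \cite[Theorem B]{FPR}, we see that kinematic integrals are invariant under bending.

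\begin{Corollary}
Let $A,\tilde A,K\subset\R^n$ be compact WDC sets, and let $f:A\to\tilde A$ be an isometry of the inner metrics. Then, for $0\le j\le n$ and Borel sets $\beta\subset A$, $\beta'\subset K$,
\[
\int \phi_j(\tilde A\cap\vartheta K,f(\beta)\cap\vartheta\beta')\,\mu(\dd\vartheta)=\int \phi_j(A\cap\vartheta K,\beta\cap\vartheta\beta')\,\mu(\dd\vartheta).
\]
\end{Corollary}

Next, the singularities of an embedding contribute no curvature if the inner metric is smooth.

\begin{Corollary}
Suppose that a relatively open subset $U$ of a locally WDC set $A$ admits a length preserving homeomorphism onto a smooth $d$-dimensional Riemannian manifold. Then the curvature measures of $A$ on $U$ are the Lipschitz--Killing curvature measures of this manifold. In particular, they are absolutely continuous with respect to $\cH^d$. If the manifold is flat, then $\phi_k(A,\cdot)$ vanishes on $U$ for $k\ne d$.
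\end{Corollary}

\begin{proof}
Embed a compact neighbourhood with smooth boundary of any point isometrically by Nash's theorem \cite{Nash}. Then apply Theorem \ref{ThmMain} and Weyl's theorem.
\end{proof}

The proof of Theorem \ref{ThmMain} rests on two structural results. The first bounds the inner distance by the bending of $g$ along the chord.

\begin{Theorem}\label{ThmCurves}
Let $A$ be locally WDC, let $0\in A$, and let $g$ be as in Section \ref{secPre}. There are $r,C>0$ such that
\[
d_A(x,y)^2\le|x-y|^2+C\int_0^1J'(t)^2\,\dd t,\qquad J:=J_g(x,y;\cdot),
\]
for all $x,y\in A\cap B_r$. In particular, $d_A(x,y)\le C|x-y|$.
\end{Theorem}

The second describes the regularity which an isometry has automatically.

\begin{Theorem}\label{ThmApprox}
In the situation of Theorem \ref{ThmMain}, let $0\in U$. There is $r>0$ with the following property. For every $\kappa>0$ there is $C_\kappa$ such that, for each $s\in(0,1/2]$, some map $G:\R^n\to\R^m$ satisfies
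\[
\|G\|\le C_\kappa s^{-\kappa}\qquad\text{and}\qquad|G-f|\le C_\kappa s^{1-\kappa}\ \text{ on }A\cap B_r .
\]
\end{Theorem}

We do not know whether $f$ itself is always the restriction of a DC map, and this will not be needed.

\section{Some auxiliary results}\label{secAux}

We start with the standard descent construction for $c$-regular functions.

\begin{Lemma}\label{LemFlow}
Let $a\ge0$ be $L$-Lipschitz and $c$-regular on an open set $\Omega$, and put $\cZ:=\{a=0\}$. There is $C=C(L,c)$ such that the following hold.
\begin{enumerate}
\item[(a)] If $B(x,Ca(x))\subset\Omega$, then $\dist(x,\cZ)\le 2a(x)/c$.
\item[(b)] If $x,y\in\cZ$ are distinct and $B(x,C|x-y|)\subset\Omega$, then $x$ and $y$ are joined by a continuous curve in $\cZ\cap B(x,C|x-y|)$.
\item[(c)] If $E$ is $(\lambda c/2)$-Lipschitz on $\Omega$, then every compact sublevel set $\{E+\lambda a\le\tau\}$ deformation retracts onto $\cZ\cap\{E\le\tau\}$.
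\end{enumerate}
\end{Lemma}

\begin{proof}
The map $\partial a$ is upper semicontinuous with convex values. A partition of unity therefore gives a smooth vector field $v$ on $\{a>0\}$ with $|v|\le1$ and $\langle\xi,v(x)\rangle\le-c/2$ for all $\xi\in\partial a(x)$. The trajectory starting at $x$ reaches $\cZ$ within time $2a(x)/c$, and we stop it there. The stopped flow is continuous, since trajectories starting near $\cZ$ are short. This gives (a). For (b), apply the resulting retraction to the segment $[x,y]$. For (c), note that $E+\lambda a$ does not increase along the flow.
\end{proof}

The next lemma is our source of rectifiable curves. It will be used in Section \ref{sub1}.

\begin{Lemma}\label{LemSelect}
For $k\in\N_0$ and $L,c>0$ there is $\eps>0$, and for each $N\in\N$ there is $\Lambda\geq 1$, with the following property. Let $t_0<t_1$, $y_0,y_1\in\R^k$ and $\rho_0:=t_1-t_0+|y_1-y_0|$. Let $a\ge0$ be a continuous function on $Q:=[t_0,t_1]\times B(y_0,\Lambda\rho_0)$ which vanishes at $(t_0,y_0)$ and $(t_1,y_1)$. Assume:
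\begin{enumerate}
\item[(i)] There are functions $a_1,\dots,a_N$ on $[t_0,t_1]\times\R^k$ such that, at each point of $Q$, $a$ agrees with one of them. Each $a_i$ is $1$-Lipschitz in $t$, and $a_i(t,\cdot)-\langle p_i,\cdot\rangle$ is $\eps$-Lipschitz for a vector $p_i$ with $|p_i|\le L$ which does not depend on $t$.
\item[(ii)] Each function $a(t,\cdot)$ is $c$-regular.
\end{enumerate}
Then $(t_0,y_0)$ and $(t_1,y_1)$ are joined in $\{a=0\}$ by the graph of a function $[t_0,t_1]\to\R^k$ with Lipschitz constant at most $\Lambda\rho_0/(t_1-t_0)$.
\end{Lemma}

\begin{proof}
We use induction on $k$. For $k=0$, condition (ii) forces $a=0$. Let $k\ge1$. Put $\cZ:=\{a=0\}$, with slices $\cZ_t\subset\R^k$. A \emph{link} is a pair of points $(t,y),(t',y')\in\cZ$ with $t<t'$, and its \emph{size} is $\rho:=t'-t+|y'-y|$. The link is \emph{$K$-good} if its points are joined in $\cZ$ by a graph with Lipschitz constant at most $K\rho/(t'-t)$.

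Constants in this proof depend only on $k,L,c,N$. All constructions for a link of size $\rho$ take place within distance $C\rho$ of it. Hence the lateral boundary of $Q$ plays no role once $\Lambda$ is large. By (i), $a$ is $1$-Lipschitz in $t$ and $(L+\eps)$-Lipschitz in $y$. By Lemma \ref{LemFlow}(a), each point of $\cZ_t$ lies within $C|t-t'|$ of $\cZ_{t'}$.

Choose $\delta=\delta(k,L,c)>0$ with the following property: if no $k$ vectors from a subset of $\overline{B_L}$ have determinant at least $\delta$ in absolute value, then this subset lies within $c/4$ of a linear hyperplane. Consider a set $\Sigma$ of $k$ indices with $|\det(p_i)_{i\in\Sigma}|\ge\delta$. If $\eps$ is small in terms of $k,L,c$, then $(a_i(t,\cdot))_{i\in\Sigma}$ is a uniformly bi-Lipschitz homeomorphism of $\R^k$. Its zero is a $C$-Lipschitz function of $t$. In this way we obtain curves $\gamma_1,\dots,\gamma_q$, where $q\le N^k$. We prove the following statement for $j=0,\dots,q$; the case $j=q$ is the lemma.
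\begin{itemize}
\item[$(\mathrm P_j)$] There is $K_j$ such that every link with $|y-\gamma_l(t)|\ge K_j\rho$ for all $l>j$ is $K_j$-good.
\end{itemize}

\emph{Proof of $(\mathrm P_0)$.} Let $Q':=[t,t']\times B(y,K\rho)$, where the constant $K$ is large in terms of the constant $\Lambda$ for $k-1$. If $a_i$ agrees with $a$ somewhere in $Q'$, then $|a_i(t,y)|\le CK\rho$. If this happened for all $i$ in one of the sets $\Sigma$, then $y$ would lie within $CK\rho$ of the corresponding point $\gamma_l(t)$. So, for large $K_0$, there is a unit vector $e$ with $|\langle p_i,e\rangle|\le c/4$ for all $a_i$ which agree with $a$ somewhere in $Q'$. Taking $\eps\le c/4$, we see that $a$ is $(c/2)$-Lipschitz in direction $e$ on $Q'$.

Let $\ell$ be the affine function with $\ell(t)=\langle y,e\rangle$ and $\ell(t')=\langle y',e\rangle$. Consider $(\tau,w)\mapsto a(\tau,w+\ell(\tau)e)$ for $w\in e^\perp$. By Clarke's chain rule, this function satisfies (ii) with $c/2$. It satisfies (i) after the time interval has been stretched to length $C\rho$. The induction hypothesis now gives $(\mathrm P_0)$.

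\emph{Proof that $(\mathrm P_{j-1})$ implies $(\mathrm P_j)$.} Stretching the time axis preserves (i) and (ii). We may therefore assume that $\rho\le2(t'-t)$, and we have to find a $C$-Lipschitz graph. If $K_j$ is large, all links used below satisfy the condition in $(\mathrm P_{j-1})$ for $l>j$. We pass to the coordinate $y-\gamma_j(t)$, which changes sizes and constants by bounded factors. Then $(\mathrm P_{j-1})$ says that there is a constant $\delta_1>0$ such that every link of size at most $\delta_1|y|$ is $C$-good. Hence we may assume that $|y|,|y'|\le C\rho$. Let $w(\tau)$ be a point of $\cZ_\tau$ nearest to $0$. The function $d(\tau):=|w(\tau)|$ is $C$-Lipschitz.

We first describe a basic move. Let $u\in\cZ_\tau$, $r:=|u|>0$ and $\tau':=\tau+\sigma r\le t'$, where $0<\sigma\le\sigma_0$ and $\sigma_0$ is a small constant. Choose $u'\in\cZ_\tau$ within $C\sigma r$ of $w(\tau')$. By Lemma \ref{LemFlow}(b), $u$ is joined to $u'$ by a curve in $\cZ_\tau\cap B_{Cr}$. If this curve enters $B_{r/2}$, we stop it when its norm first equals $r/2$. On the resulting curve take a chain $u_0,\dots,u_\nu$ from $u$ to the endpoint, with steps at most $\delta_1r/8$ and with $\nu\ge1$ minimal. By minimality and a packing argument, $\nu\le C$.

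For $i\ge1$, move $u_i$ by at most $C\sigma r$ into the slice at time $\tau+i\sigma r/\nu$. If the curve was not stopped, move $u_\nu$ to $w(\tau')$. For small $\sigma_0$, consecutive points then form $C$-good links. Thus a graph in $\cZ$ with Lipschitz constant $C/\sigma$ leads from $(\tau,u)$ to a point $(\tau',u'')$ with
\[
u''=w(\tau')\qquad\text{or}\qquad|u''|\le 3r/4 .
\]
If $u=w(\tau)$, the curve is not stopped, and the first alternative holds.

Starting at $(t,y)$, we repeat this move with a fixed small $\sigma$. After finitely or infinitely many steps we arrive at a point $(\tau_1,w(\tau_1))$ with $\tau_1-t\le4\sigma|y|\le(t'-t)/3$. Reversing time, we join $(t',y')$ in the same way to a point $(\tau_2,w(\tau_2))$ with $t'-\tau_2\le(t'-t)/3$.

The function $d$ is Lipschitz, and $d\le C(\tau_2-\tau_1)$. Hence $\{d>0\}\cap[\tau_1,\tau_2]$ has a locally finite subdivision into intervals $[\tau,\tau+\sigma d(\tau)]$ with $1/C\le\sigma\le\sigma_0$. On each of them we use the basic move, and on $\{d=0\}$ we use the value $0$. The resulting function is bounded by $Cd$ and is $C$-Lipschitz on $[\tau_1,\tau_2]$. This proves $(\mathrm P_j)$.
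\end{proof}

We also need a smoothing procedure for which the Hessian at a single point controls the function along a whole segment. It will be used in Section \ref{sub3}.

\begin{Lemma}\label{LemSmooth}
There is an absolute constant $c_0\in(0,1)$ with the following property. Let $F:\R^n\to\R$ satisfy $\|F\|\le K$, where $K\ge1$, and let $s\in(0,1/2]$. There are smooth $CK$-Lipschitz functions $F_s$ and $\Psi$ such that $|\nabla^2F_s|\le\nabla^2\Psi$, $|F_s-F|\le Cs\log(K/s)$ on $B_1$, and
\[
|F_s(x+v)-F_s(x)-\langle\nabla F_s(x),v\rangle|\le s\qquad\text{whenever}\quad\nabla^2\Psi(x)(v,v)\le c_0s .
\]
\end{Lemma}

\begin{proof}
Write $F=u^+-u^-$, where each $u^\pm$ is the sum of $|\cdot|$ and a convex $2K$-Lipschitz function. For $u=u^\pm$, with Legendre transform $u^*$, put
\[
u_s(x):=s\log\int_{\R^n}\exp\frac{\langle p,x\rangle-u^*(p)}{s}\,\dd p .
\]
Let $x\in B_1$. The concave function $p\mapsto\langle p,x\rangle-u^*(p)$ equals $-\infty$ for $|p|>3K$ and has maximum $u(x)$. It is at least $u(x)-2$ on the unit ball about a subgradient of $u-|\cdot|$ at $x$. By concavity it is at least $u(x)-2s$ on a ball of radius $s$. Hence $|u_s(x)-u(x)|\le Cs\log(K/s)$.

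For any $x$, let $p$ be a random vector whose density is proportional to the integrand. This density is log-concave, $\nabla u_s(x)=\mathbb Ep$ and $\nabla^2u_s(x)=\operatorname{Cov}(p)/s$. With $Y:=\langle p-\mathbb Ep,v\rangle/s$ we have
\[
u_s(x+v)-u_s(x)-\langle\nabla u_s(x),v\rangle=s\log\mathbb Ee^Y,\qquad\operatorname{Var}Y=\nabla^2u_s(x)(v,v)/s .
\]
By Borell's lemma \cite{Borell}, there is an absolute constant $c_0$ such that $1\le\mathbb Ee^Y\le e$ for every centred log-concave random variable $Y$ of variance at most $c_0$. Now take $F_s:=u^+_s-u^-_s$ and $\Psi:=u^+_s+u^-_s$.
\end{proof}

\section{Proof of Theorem \ref{ThmMain}}\label{secProof}

The proof has five steps. The first two concern a single WDC set: we construct nearly straight curves, and we locate the shortest paths. In the third step we approximate the isometry. In the fourth we deform $A$ into an approximate graph of $f$ and estimate the variation of a curvature integral. The same can be done starting from $\tilde A$, and the last step compares the two deformations where they meet.

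Since the assertion is local, we assume that $0\in U$ and $f(0)=0$. Objects associated with $\tilde A$ carry a tilde. ``Near the origin'' means in a ball about $0$ whose radius depends only on $A$, $\tilde A$ and $f$. Let $L$ be a Lipschitz constant for $g^\pm$, $g$ and $a$.

\subsection{Nearly straight curves}\label{sub1}

\begin{proof}[Proof of Theorem \ref{ThmCurves}]
Let $x,y\in A$ be near the origin. If $J=0$, then the segment $[x,y]$ lies in $A$, by \eqref{chord}. Otherwise $J>0$ on $(0,1)$. We construct a curve $\gamma$ in $A$ from $x$ to $y$ with
\begin{equation}\label{straight}
|\gamma'(t)-(y-x)|\le C\,\frac{J(t)}{t(1-t)} .
\end{equation}
This suffices, since $\int|\gamma'|^2=|x-y|^2+\int|\gamma'-(y-x)|^2$, and Hardy's inequality bounds the last term by $C\int(J')^2$.

For each $t\in(0,1)$, fix a point of $A$ within $2J(t)/c$ of $x_t$. This is possible by \eqref{chord} and Lemma \ref{LemFlow}(a). The points $2^{-i}$ and $1-2^{-i}$, $i\ge1$, divide $(0,1)$ into intervals. Let $I$ be one of them, and put $h:=\min_IJ$. The concentric interval $3I$ of three times the length lies in $[0,1]$, and $J\le3h$ on $3I$ by concavity.

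Since $g^+=g^-$ at $x$ and at $y$, the two functions have the same secant $\ell(t)$ along the segment. The functions
\[
\hat g^\pm(t,u):=\big(g^\pm(x_t+hu)-\ell(t)\big)/h
\]
are convex, $L$-Lipschitz in $u$, and bounded in absolute value by $3+L|u|$ for $t\in3I$. Let $\Lambda'$ be a constant to be specified. On $I\times B_{\Lambda'}$, the $t$-components of all subgradients of $\hat g^\pm$ are then at most $2(3+L\Lambda')/|I|$ in absolute value. Divide $I$ into $\nu\ge4(3+L\Lambda')$ equal parts and rescale each part to unit length. These components are now at most $1/2$ in absolute value.

Take $\eps$ from Lemma \ref{LemSelect} for $(n,2L,c)$. Form pieces of $\hat g^\pm$ as in Section \ref{secPre}, using the affine minorants whose $t$-slope lies in $[-1/2,1/2]$ and whose $u$-gradient lies in a prescribed set of diameter $\eps/2$. The differences of these pieces show that $\hat g^+-\hat g^-=a(x_t+hu)/h$ satisfies (i) for $|u|<\Lambda'$, with a number $N$ that depends only on $n,L,c$. Condition (ii) holds as well.

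The points fixed above have $|u|\le6/c$ at the division times. With $\Lambda':=6/c+\Lambda(1+12/c)$, Lemma \ref{LemSelect} joins consecutive ones by curves with $|\gamma'-(y-x)|\le C\nu h/|I|$. Together these curves form a curve from $x$ to $y$ which satisfies \eqref{straight}.
\end{proof}

In particular, shortest paths between points near the origin exist and stay near the origin. Let $\gamma$ be such a path, let $t_1<t_2$, and let $v$ be the affine map which agrees with $\gamma$ at $t_1$ and $t_2$. Let $J$ be the secant of $g\circ v$ over $[t_1,t_2]$ minus $g\circ v$. Theorem \ref{ThmCurves}, applied to $\gamma(t_1)$ and $\gamma(t_2)$, gives
\begin{equation}\label{energy}
\int_{t_1}^{t_2}|\gamma'-v'|^2\le C\int_{t_1}^{t_2}(J')^2 .
\end{equation}

\subsection{Shortest paths}\label{sub2}

The right side of \eqref{energy} is sensitive to bending near the endpoints, which the Jensen gap at an interior point hardly detects. The next result removes this defect, at the cost of a larger convex function and a small power loss.

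\begin{Proposition}\label{PropPaths}
For every $\kappa>0$ there are a convex Lipschitz function $g^\circ$ on $\R^n$ and a constant $C_\kappa$ such that every shortest path $\gamma$ between points $x,y\in A$ near the origin satisfies
\[
|\gamma(t)-x_t|\le C_\kappa s^{-\kappa}\big(J_{g^\circ}(x,y;t)+s\big),\qquad t\in[0,1],\ s\in(0,1].
\]
\end{Proposition}

\begin{proof}
Let $R$ be a large number. In this proof, $C$, $C_0$ and $C_1$ do not depend on $R$. Let $g_1,\dots,g_N$ be the $\eps$-pieces of $g$ for $\eps:=R^{-2}$, and put $g^\circ:=g+\sum_ig_i$. The concave function $J_{g^\circ}(x,y;\cdot)+s$ is the infimum of its affine majorants. So let $\lambda$ be such a majorant. We have to bound $|\gamma(t)-x_t|/\lambda(t)$ by $C_\kappa s^{-\kappa}$.

\emph{A projective normalization.} Let $\ell(t):=(1-t)g(x)+tg(y)$, and put
\[
\tau:=\frac{t\lambda(1)}{\lambda(t)},\qquad u(\tau):=\frac{\gamma(t)-x_t}{\lambda(t)},\qquad \hat g(\tau,w):=\frac{g(x_t+\lambda(t)w)-\ell(t)}{\lambda(t)} .
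\]
Define $\hat g_i$ by the same formula with $g_i$ in place of $g$, keeping $\ell$. We have $t/\lambda(t)=\tau/\lambda(1)$ and $(1-t)/\lambda(t)=(1-\tau)/\lambda(0)$. Thus division by $\lambda$ turns affine functions of $t$ into affine functions of $\tau$. Hence the $\hat g_i$ are convex on $[0,1]\times\R^n$, and $\hat g=\max_i\hat g_i$.

Put $\alpha_i:=-\hat g_i(0,0)\ge0$, $\beta_i:=-\hat g_i(1,0)\ge0$ and $o_i(\tau):=(1-\tau)\alpha_i+\tau\beta_i$. The Jensen gaps of $g$ and $g_i$ are at most $\lambda$, and so
\begin{equation}\label{cone}
|\hat g(\tau,w)|\le1+L|w|,\qquad|\hat g_i(\tau,w)+o_i(\tau)-\langle p_i,w\rangle|\le1+\eps|w| .
\end{equation}
Since $\gamma$ has bounded speed and $\lambda\ge s$, we also have
\begin{equation}\label{start}
|u(\tau)|\le C\min\{\tau,1-\tau\}/s .
\end{equation}

If a function $z$ vanishes at both ends of an interval, then
\[
\int (z')^2\,\dd t=\int\lambda^2\big((z/\lambda)'\big)^2\,\dd t=\lambda(0)\lambda(1)\int\Big(\frac{\dd(z/\lambda)}{\dd\tau}\Big)^2\dd\tau .
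\]
Therefore \eqref{energy} keeps its form. Explicitly, let $\tau_1<\tau_2$, let $v$ be affine with $v=u$ at $\tau_1$ and $\tau_2$, and put $F(\tau):=\hat g(\tau,v(\tau))$. Let $J$ be the secant of $F$ over $[\tau_1,\tau_2]$ minus $F$. Then \eqref{energy} and \eqref{gap} give
\begin{equation}\label{energy2}
\int_{\tau_1}^{\tau_2}|u'-v'|^2\le C\max J\cdot\big(F'(\tau_2-)-F'(\tau_1+)\big).
\end{equation}

\emph{A crude growth bound.} For $0<\tau\le1/2$, let $S(\tau)$ be the larger of $R^2$ and the maximum of $|u|$ on $[0,\tau]\cup[1-\tau,1]$. For $\tau\le1/4$, apply \eqref{energy2} on $[\tau,1-\tau]$. Here $|v|\le2S(\tau)$ and $|F|\le CS(\tau)$ on all of $[0,1]$. By convexity, the right side of \eqref{energy2} is at most $CS(\tau)^2/\tau$. The Cauchy--Schwarz inequality yields
\begin{equation}\label{crude}
S(\tau')\le C\sqrt{\tau'/\tau}\;S(\tau),\qquad\tau\le\tau'\le1/2 .
\end{equation}

\emph{Regular scales.} Let $\tau_2=R^2\tau_1\le1/4$, $S_1:=S(\tau_1)$ and $S_2:=S(\tau_2)$. Then $R^2\le S_1\le S_2\le CRS_1$. We call $\tau_1$ \emph{regular} if none of the numbers $\alpha_i,\beta_i$ lies in
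\begin{equation}\label{windows}
[S_1,C_1S_2]\cup[S_2/\tau_2,C_1S_1/\tau_1],
\end{equation}
where $C_1\ge1$ is specified below. We claim that
\begin{equation}\label{regular}
S(R\tau_1)\le C_0S(\tau_1)\qquad\text{for regular }\tau_1 .
\end{equation}

By symmetry, it suffices to estimate $u$ on $[\tau_1,R\tau_1]$. Let $v,F,J$ be as in \eqref{energy2}, and put $F_i(\tau):=\hat g_i(\tau,v(\tau))$. We have $|v'|\le CS_2/\tau_2$. Hence $|v|\le CS_1$ on $[0,R\tau_1]$ and $|v|\le CS_2$ on $[0,2\tau_2]$. Choose $j$ and $i$ with $F_j(\tau_1)=F(\tau_1)$ and $F_i(\tau_2)=F(\tau_2)$. By \eqref{cone}, $o_j(\tau_1)\le CS_1$ and $o_i(\tau_2)\le CS_2$. So, for a suitable $C_1$,
\[
\beta_j\le C_1S_1/\tau_1,\qquad\alpha_i\le C_1S_2,\qquad\beta_i\le C_1S_2/\tau_2 .
\]
Regularity improves the first two bounds to $\beta_j\le S_2/\tau_2$ and $\alpha_i\le S_1$.

Using convexity, \eqref{cone} and $1\le\eps S_1$, we obtain
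\begin{align*}
F'(\tau_1+)&\ge\frac{F_j(\tau_1)-F_j(0)}{\tau_1}\ge-\beta_j-L|v'|-\frac{C\eps S_1}{\tau_1}\ge-\frac{CS_2}{\tau_2},\\
F'(\tau_2-)&\le\frac{F(2\tau_2)-F(\tau_2)}{\tau_2}\le\frac{CS_2}{\tau_2}.
\end{align*}
Next, $F\ge F_i$, with equality at $\tau_2$. So $J$ is at most the Jensen gap of $F_i$ plus $F(\tau_1)-F_i(\tau_1)$. By \eqref{cone}, this gives
\[
\max J\le C(1+\eps S_2)+CS_1+o_i(\tau_1)\le CS_1 .
\]
Hence the right side of \eqref{energy2} is at most $CS_1S_2/\tau_2$. On $[\tau_1,R\tau_1]$ it follows that
\[
|u-v|^2\le CR\tau_1S_1S_2/\tau_2=CS_1S_2/R\le CS_1^2 .
\]
This proves \eqref{regular}. We may assume that $C_0\ge C_1$.

\emph{Counting the remaining scales.} Put $\sigma_l:=R^{-l}/4$. Call $l\ge2$ \emph{exceptional} if $S(\sigma_{l-1})>C_0S(\sigma_l)$. Then one of the $2N$ numbers $\omega\in\{\alpha_i,\beta_i\}$ lies in one of the two intervals \eqref{windows} for $\tau_1=\sigma_l$.

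Fix $\omega$. If it lay in the first interval for four exceptional indices $l_1<l_2<l_3<l_4$, we would get the contradiction
\[
\omega\le C_1S(\sigma_{l_4-2})\le C_1S(\sigma_{l_2})<S(\sigma_{l_2-1})\le S(\sigma_{l_1})\le\omega .
\]
The second interval is $[q_{l-2},C_1q_l]$, where $q_l:=S(\sigma_l)/\sigma_l$. For large $R$, \eqref{crude} gives $q_l\ge2C_1q_{l-1}$. So $\omega$ lies in the second interval for at most three indices. Thus there are at most $12N$ exceptional indices.

By \eqref{start}, $S(\sigma_l)\le R^2+C$ as soon as $\sigma_l\le s$. Starting from the first such $l\geq 1$, we pass to larger scales. At most $1+\log(1/s)/\log R$ steps are needed. Each costs a factor $C_0$, except for at most $12N$ steps and the final step to $1/2$, where we use \eqref{crude}. Therefore
\[
\max|u|\le S(1/2)\le C(R)\,s^{-\log C_0/\log R},
\]
where $C(R)$ depends on $R$ but not on $x,y,s,\lambda$. It remains to choose $R$ with $\log C_0/\log R\le\kappa$.
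\end{proof}

\subsection{Approximation of the isometry}\label{sub3}

From now on $\kappa>0$ is fixed and $s\in(0,1/2]$ is a parameter. The letter $M$ denotes quantities bounded by $C_\kappa s^{-b\kappa}$, where $b$ depends only on $n$ and $m$. Like $C$, it may increase from one occurrence to the next. Polynomials in $M$ and $\log(1/s)$ are again of this type. Since $b$ increases only finitely often, the exponent $b\kappa$ is as small as we wish if $\kappa$ is small.

By Theorem \ref{ThmCurves}, $f$ is bi-Lipschitz near the origin. It preserves inner distances there and maps shortest paths to shortest paths. Put $\zeta(x):=(x,f(x))$, and let $\Gamma$ be the graph of $f$ over the intersection of $A$ with a small closed ball about $0$.

\begin{proof}[Proof of Theorem \ref{ThmApprox}]
Apply Proposition \ref{PropPaths} to a shortest path and to its image. With the convex $M$-Lipschitz function $\Theta(x,\tilde x):=C_\kappa s^{-\kappa}(g^\circ(x)+\tilde g^\circ(\tilde x))$ we get
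\begin{equation}\label{two}
\dist\big((1-t)z+tz',\Gamma\big)\le J_\Theta(z,z';t)+Ms
\end{equation}
for $z,z'\in\Gamma$ near the origin.

Now consider a convex combination $\bar z=\sum_{j=1}^k\lambda_jz_j$ of $k\le n+2$ points $z_j=\zeta(x_j)$ near the origin. Put $\bar x:=\sum_j\lambda_jx_j$ and $J:=\sum_j\lambda_j\Theta(z_j)-\Theta(\bar z)$. We show by induction on $k$ that $\dist(\bar z,\Gamma)\le M(J+s)$. Write $\bar z=(1-\lambda_k)z'+\lambda_kz_k$, and let $J^*$ be the gap belonging to the combination $z'$ of the first $k-1$ points. Then $J=(1-\lambda_k)J^*+J_\Theta(z',z_k;\lambda_k)$. Let $z''\in\Gamma$ be nearest to $z'$, so that $|z''|\le2|z'|$. Applying \eqref{two} to $z''$ and $z_k$, we obtain
\[
\dist(\bar z,\Gamma)\le(1+2\Lip\Theta)(1-\lambda_k)|z'-z''|+J_\Theta(z',z_k;\lambda_k)+Ms,
\]
and the claim follows. As $f$ is Lipschitz, there is therefore a number $K$ with $1\le K\le M$ such that
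\begin{equation}\label{many}
|\zeta(x)-\bar z|\le C|x-\bar x|+K(J+s)
\end{equation}
for all $x,x_1,\dots,x_k\in A_0:=A\cap\overline{B_{2r}}$. The radius $r$ does not depend on $\kappa$ or $s$.

\emph{Approximation on one piece.} Let $\Theta_1,\dots,\Theta_N$ be the $\eps$-pieces of $\Theta$ for $\eps:=1/(2K)$. Then $N\le M$. The sets $E_i:=\{x\in A_0:\Theta_i(\zeta(x))=\Theta(\zeta(x))\}$ cover $A_0$, and we discard the empty ones. Fix $i$, and put $\theta:=\Theta_i-\langle p_i,\cdot\rangle$. If $x,x_1,\dots,x_k\in E_i$, then $J\le\sum_j\lambda_j\theta(z_j)-\theta(\bar z)$. Since $\theta$ is $\eps$-Lipschitz, \eqref{many} gives
\[
\theta(\zeta(x))\le\sum_j\lambda_j\theta(z_j)-J+\tfrac12(J+s)+C\eps|x-\bar x| .
\]
Fix a coordinate $f_l$ of $f$. Multiply the last inequality by $2K$ and use \eqref{many} once more. We find that both $\psi=2K\theta\circ\zeta$ and $\psi=2K\theta\circ\zeta+f_l$ satisfy
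\[
\psi(x)\le\sum_j\lambda_j\psi(x_j)+C|x-\bar x|+2Ks .
\]
For $x\in\R^n$, let $\hat\psi(x)$ be the infimum of $\sum_j\lambda_j\psi(x_j)+C|x-\bar x|$ over all convex combinations of points of $E_i$. This function is convex and $C$-Lipschitz. By Carath\'eodory's theorem in $\R^{n+1}$, combinations of $n+2$ points suffice. Hence $\psi-2Ks\le\hat\psi\le\psi$ on $E_i$. The difference $F_i$ of the two functions $\hat\psi$ thus satisfies
\[
\|F_i\|\le C,\qquad|F_i-f_l|\le2Ks\ \text{ on }E_i .
\]

\emph{Gluing.} Extend $f_l$ from $A_0$ to a Lipschitz function $\bar f$ on $\R^n$. By Lemma \ref{LemFlow}(a), we have $\dist(x,A_0)\le C(a(x)+\dist(x,B_r))$ on $\R^n$. Hence
\[
\min_i|\bar f-F_i|\le\omega:=2Ks+C\big(a+\dist(\cdot,B_r)\big).
\]
Let $F_{(1)}\le\dots\le F_{(N)}$ be the pointwise increasing rearrangement of the $F_i$, and put
\[
F^j:=F_{(j)}-\sum_{i<j}\min\{F_{(i+1)}-F_{(i)},2\omega\}.
\]
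By Lemma \ref{LemMix} and \eqref{comp}, $\|F^j\|\le M$. Define $G_l:=F^j$ on the closed set $\{|\bar f-F_{(j)}|\le\omega\}$. These sets cover $\R^n$. If a point lies in two of them, then all intermediate gaps $F_{(i+1)}-F_{(i)}$ are at most $2\omega$ there, and the two definitions agree. So $G_l$ is continuous, and Lemma \ref{LemMix} gives $\|G_l\|\le M$. Finally, $|G_l-\bar f|\le2N\omega$, which is at most $Ms$ on $A\cap B_r$. Since $\kappa$ is arbitrary, the theorem follows.
\end{proof}

We now pass to a smooth approximation which is almost isometric in a pointwise sense.

\begin{Proposition}\label{PropSmooth}
There is $r>0$ such that the following holds for small $\kappa$ and $s$. There are smooth maps $G:\R^n\to\R^m$ and $\Psi:\R^n\to\R$, both $M$-Lipschitz on $B_1$, such that
\begin{enumerate}
\item[(a)] $|G-f|\le Ms$ on $A\cap B_{2r}$;
\item[(b)] $\nabla^2\Psi\ge I$, and $|\nabla^2G_l|\le\nabla^2\Psi$ for all $l$;
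\item[(c)] $|DG^\top DG-I|\le M\sqrt s\,\nabla^2\Psi$ at all $x\in B_r$ with $a(x)\le s$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $G^0$ be the map from Theorem \ref{ThmApprox}. Apply Lemma \ref{LemSmooth} to the coordinates of $G^0$ and to $a$, $g$ and $\tilde g\circ G^0$. Let $G$ be the smoothed map, and let $\Psi$ be the sum of $|x|^2/2$ and all the functions $\Psi$ provided by the lemma. Then (a) and (b) hold.

For (c), fix $x$ and a unit vector $\xi$. Put $h:=\nabla^2\Psi(x)(\xi,\xi)\ge1$ and $\rho:=\sqrt{c_0s/h}$. On the segment $x+[-\rho,\rho]\xi$, each of $G$, $a$, $g$ and $\tilde g\circ G^0$ is within $Ms$ of an affine function. For $G$, this is its first order Taylor polynomial at $x$. Since $a\ge0$ and $a(x)\le s$, we get $a(x\pm\rho\xi)\le Ms$. Hence there are points $x_\pm\in A$ with
\[
x_\pm=x\pm\rho\xi+O(Ms),\qquad f(x_\pm)=G(x)\pm\rho\,DG(x)\xi+O(Ms).
\]
The gaps $J_g(x_-,x_+;\frac12)$ and $J_{\tilde g}(f(x_-),f(x_+);\frac12)$ are at most $Ms$. By concavity, the same holds for their maxima over $t$. By Theorem \ref{ThmCurves} and \eqref{gap}, both $|x_+-x_-|^2$ and $|f(x_+)-f(x_-)|^2$ are within $Ms(\rho+s)$ of the square of the common inner distance. Consequently,
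\[
\big||DG(x)\xi|^2-1\big|\le M\Big(\frac s\rho+\frac{s^2}{\rho^2}\Big)\le M\big(\sqrt{sh}+sh\big)\le M\sqrt s\,h .\qedhere
\]
\end{proof}

\subsection{The deformation}\label{sub4}

Fix $\varrho>0$ so small that $3\varrho$ is less than the radii in Proposition \ref{PropSmooth} for $f$ and for $f^{-1}$, and such that $\Gamma$ contains all points of the graph of $f$ in $B_{3\varrho}$. We also fix three smooth functions, on which the constants may now depend:
\begin{itemize}
\item $P:\R^{n+m}\to[0,4]$, with $P=0$ on $B_\varrho$ and $P=4$ outside $B_{2\varrho}$;
\item $\psi:\R^{n+m}\to[-1,1]$, with compact support in $B_\varrho$;
\item $\eta:\R\to\R$, with $\eta=0$ on $[1,\infty)$ and $\eta'$ compactly supported in $(0,1)$.
\end{itemize}
For $t\in[0,\pi/4]$ and $\eps\in[0,1]$, put
\[
Z(x):=(x,G(x)),\qquad X(x):=(x\cos t,G(x)\sin t),
\]
and define, for $x\in\R^n$ and $y\in\R^{n+m}$,
\[
H(x,y):=\tfrac12|X(x)-y|^2+(P+\eps\psi)(Z(x))+\lambda a_\delta(x).
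\]
The term $P$ localizes the problem: if $H\le3$, then $|Z(x)|<2\varrho$ and $|y|\le C$. For such $y$, the sum of the first two terms of $H$ is $M$-Lipschitz in $x\in B_{3\varrho}$. We choose $\lambda\le M$ such that $\lambda c/4$ exceeds both this Lipschitz constant and $1$.

By the upper semicontinuity of $\partial a$, we have $|\nabla a_\delta|\ge c/2$ on $\{|x|\le2\varrho,\ a\ge s\}$ for all sufficiently small $\delta\le s$. We consider only such $\delta$. Then
\begin{equation}\label{nearA}
\nabla_xH(x,y)=0,\quad H(x,y)\le3\qquad\Longrightarrow\qquad a(x)<s .
\end{equation}

Write $y=(y_1,z)$ with $z\in\R^m$. The equation $\nabla_xH=0$ determines $y_1$ as a smooth function of $(x,z)$ and of the parameters. Put $Y(x,z):=(y_1(x,z),z)$. Let $\mathsf H$ and $T$ be the values of $H$ and $\nabla_x^2H$ at $(x,Y(x,z))$. Then
\begin{equation}\label{DY}
DY=\begin{pmatrix}T/\cos t&-DG^\top\tan t\\0&I\end{pmatrix}.
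\end{equation}
The curvature integral that we deform is
\[
W(t,\eps):=\int_{\R^n\times\R^m}\eta(\mathsf H)\det DY\,\dd x\,\dd z .
\]
Its integrand has compact support. The first of the following identities takes the place of Schl\"afli's formula.

\begin{Lemma}\label{LemVar}
We have
\begin{align*}
\partial_tW&=\frac{\sin t}{\cos^{n-1}t}\int\eta(\mathsf H)\tr\big(\adj(T)\,(DG^\top DG-I)\big)\,\dd x\,\dd z,\\
\partial_\eps W&=\int\eta'(\mathsf H)\,\psi(Z)\det DY\,\dd x\,\dd z .
\end{align*}
\end{Lemma}

\begin{proof}
A dot denotes the derivative with respect to $t$ or $\eps$ at fixed $(x,z)$. Put $V:=(P+\eps\psi)\circ Z$ and $\Omega:=\dd Y_1\wedge\dots\wedge\dd Y_{n+m}$. For an $\R^{n+m}$-valued function $v$ of $(x,z)$, let
\[
\iota_v:=\sum_i(-1)^{i-1}v_i\,\dd Y_1\wedge\dots\wedge\widehat{\dd Y_i}\wedge\dots\wedge\dd Y_{n+m}.
\]
Then $\dot\Omega=\dd\iota_{\dot Y}$. Since $\nabla_xH=0$, we have
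\[
\dd\mathsf H=\langle Y-X,\dd Y\rangle,\qquad\dot{\mathsf H}=\langle Y-X,\dot Y-\dot X\rangle+\dot V .
\]
Hence $\dot{\mathsf H}\,\Omega=\dd\mathsf H\wedge\iota_{\dot Y-\dot X}+\dot V\Omega$, and Stokes' theorem gives
\[
\dot W=\int\eta'(\mathsf H)\dot V\,\Omega+\int\eta(\mathsf H)\,\dd\iota_{\dot X}.
\]
For the derivative in $\eps$ we have $\dot X=0$ and $\dot V=\psi(Z)$. For the derivative in $t$ we have $\dot V=0$, and $\dd\iota_{\dot X}=\tr(D\dot X\,\adj(DY))\,\dd x\,\dd z$. If $T$ is invertible, then \eqref{DY} and $\dot X=(-x\sin t,G\cos t)$ give
\[
\tr\big(D\dot X\,(DY)^{-1}\big)=\sin t\cos t\,\tr\big(T^{-1}(DG^\top DG-I)\big).
\]
Multiplication by $\det DY=\det T/\cos^nt$ yields a polynomial identity in the entries of $T$. It therefore holds for singular $T$ as well.
\end{proof}

On $\{\mathsf H\le3\}$, Proposition \ref{PropSmooth}(b) and $|\nabla^2a_\delta|\le\nabla^2g_\delta$ show that $|T|\le M\nabla^2(\Psi+g_\delta)$. By \eqref{nearA}, Proposition \ref{PropSmooth}(c) applies on this set. So \eqref{matrix} and \eqref{MA} give, uniformly in $\delta$,
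\begin{equation}\label{bounds}
\int_{\{\mathsf H\le3\}}|\det DY|\,\dd x\,\dd z\le M,\qquad|\partial_tW|\le M\sqrt s .
\end{equation}

Now let $t=0$, and put $V_\delta:=(P+\eps\psi)\circ Z+\lambda a_\delta$. Then
\[
\mathsf H=\tfrac12|\nabla V_\delta|^2+\tfrac12|z|^2+V_\delta,\qquad\det DY=\det(I+\nabla^2V_\delta).
\]
We differentiate the formula for $\partial_\eps W$ once more and use $|\nabla^2(\psi\circ Z)|\le M\nabla^2\Psi$. By \eqref{matrix} and \eqref{MA} again,
\begin{equation}\label{second}
|\partial_\eps^2W(0,\eps)|\le M .
\end{equation}

For $\eps=0$, we have $V_\delta=\lambda a_\delta$ near the support of $\psi\circ Z$. We apply \eqref{Steiner} to
\[
F(x,\rho):=\psi(Z(x))\int_{\R^m}\eta'\big(\tfrac12\rho^2+\tfrac12|z|^2+\lambda a(x)\big)\,\dd z .
\]
Replacing $a_\delta$ by $a$ in the argument of $\eta'$ does not affect the limit, since $a_\delta\to a$ uniformly and the determinants are bounded in $L^1$. As $a=0$ on $A$ near the origin, we obtain
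\begin{equation}\label{limit}
\lim_{\delta\to0}\partial_\eps W(0,0)=\sum_kc_k\int\psi\circ Z\,\dd\phi_k(A,\cdot),\qquad c_k:=\int_{\R^{n+m-k}}\eta'(|w|^2/2)\,\dd w .
\end{equation}

\subsection{Comparing the two sides}\label{sub5}

Exchange the roles of $A$ and $\tilde A$, and of the two factors of $\R^n\times\R^m$, keeping $P$, $\psi$ and $\eta$. This gives a smooth approximation $\tilde G$ of $f^{-1}$, the map $\tilde Z(\tilde x):=(\tilde G(\tilde x),\tilde x)$, and functions $\tilde H$ and $\tilde W$. They satisfy \eqref{bounds}, \eqref{second} and \eqref{limit} with the same numbers $c_k$. We claim that
\begin{equation}\label{middle}
|W(\pi/4,\eps)-\tilde W(\pi/4,\eps)|\le Ms .
\end{equation}

Let $t=\pi/4$. By Sard's theorem, $H_y:=H(\cdot,y)$ and $\tilde H_y:=\tilde H(\cdot,y)$ have only nondegenerate critical points for almost all $y$. By the area formula and Morse theory,
\[
W=\int\sum_{\nabla H_y(x)=0}(-1)^{\operatorname{index}(x)}\eta(H_y(x))\,\dd y=-\int\int_0^1\eta'(\tau)\,\chi(\{H_y\le\tau\})\,\dd\tau\,\dd y,
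\]
and likewise for $\tilde W$. Only $|y|\le C$ contributes.

For $w\in\R^{n+m}$, put $E(w):=\frac12|w/\sqrt2-y|^2+(P+\eps\psi)(w)$, and let $\Gamma_\tau:=\Gamma\cap\{E\le\tau\}$. Then $H_y=E\circ Z+\lambda a_\delta$. There is $\sigma\le Ms$ such that
\[
|H_y-(E\circ Z+\lambda a)|\le\sigma,\qquad|E\circ Z-E\circ\zeta|\le\sigma\ \text{ on }A\cap B_{3\varrho},
\]
and such that the same holds on the other side. We identify $\Gamma_\tau$ with its projections to $A$ and $\tilde A$. For levels below $3$, Lemma \ref{LemFlow}(c) retracts $\{E\circ Z+\lambda a\le\tau\}$ onto $A\cap\{E\circ Z\le\tau\}$. For $\tau\le1$ and small $s$, we thus have continuous maps
\[
\{H_y\le\tau-4\sigma\}\to\Gamma_{\tau-2\sigma}\hookrightarrow\{\tilde H_y\le\tau\}\to\Gamma_{\tau+2\sigma}\hookrightarrow\{H_y\le\tau+4\sigma\}.
\]
The first and third are the retractions onto $A$ and $\tilde A$. The third is the identity on $\tilde A$. So the composition is the retraction onto $A$, which is homotopic to the inclusion. The same holds with $H$ and $\tilde H$ exchanged.

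By Lemma \ref{LemMorse}, $|W-\tilde W|$ is at most $C\sigma$ times the integral over $y$ of the number of critical points of $H_y$ and $\tilde H_y$ with values at most $2$. By the area formula and \eqref{bounds}, this integral is at most $M$. This proves \eqref{middle}.

From \eqref{bounds} and \eqref{middle} we get $|W(0,\eps)-\tilde W(0,\eps)|\le M\sqrt s$ for all $\eps\in[0,1]$. We use this for $\eps=0$ and $\eps=s^{1/4}$. Taylor's formula and \eqref{second} give
\[
|\partial_\eps W(0,0)-\partial_\eps\tilde W(0,0)|\le Ms^{1/4}.
\]
Choose $\kappa$ so small that $M\le C_\kappa s^{-1/8}$ here and in all preceding estimates. Let first $\delta\to0$, using \eqref{limit}, and then $s\to0$, using Proposition \ref{PropSmooth}(a). We arrive at
\[
\sum_kc_k\Big(\int_U\psi(x,f(x))\,\phi_k(A,\dd x)-\int_{\tilde U}\psi(f^{-1}(\tilde x),\tilde x)\,\phi_k(\tilde A,\dd\tilde x)\Big)=0 .
\]
The sum extends over $0\le k\le\max\{n,m\}<n+m$. For these $k$, the number $c_k$ is a positive multiple of $\int_0^\infty\eta'(r^2/2)\,r^{n+m-k-1}\,\dd r$. These moments are linearly independent as functionals of $\eta'$, so each bracket vanishes. Since $\psi$ is arbitrary, the images of $\phi_k(A,\cdot)$ and $\phi_k(\tilde A,\cdot)$ on the graph of $f$ agree near the origin. As the origin was an arbitrary point of $U$, Theorem \ref{ThmMain} follows. \qed

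\appendix
\numberwithin{Theorem}{section}

\section{Two comparison lemmas}\label{secA}

The first lemma is the mixing lemma of \cite{VZ}. We include the proof, since we need the polynomial dependence on $N$.

\begin{Lemma}\label{LemMix}
Let $F:\R^n\to\R$ be continuous, and suppose that at each point it agrees with one of $F_1,\dots,F_N$. Then $\|F\|\le CN^2\max_i\|F_i\|$, where $C$ is an absolute constant.
\end{Lemma}

\begin{proof}
Write $F_i=u_i-v_i$ with convex Lipschitz functions $u_i,v_i$, and put $w_i:=u_i+v_i$. Each summand of
\[
w:=\sum_iw_i+\sum_{i<j}\big(|F_i-F_j|+w_i+w_j\big)
\]
is convex. Since $\Lip F\le\max_i\Lip F_i$, it suffices to show that $w+F$ is convex on every line.

Fix a point $x$ on the line. There are $i,j$ and a sequence $h\to0$ such that $F(x+h)=F_i(x+h)$ and $F(x-h)=F_j(x-h)$. By continuity, $F_i(x)=F_j(x)=F(x)$. For the second symmetric differences $\Delta$ at $x$ with step $h$, this gives $\Delta F\ge\Delta F_i-\Delta|F_i-F_j|$. Hence $\Delta(w+F)\ge0$. A continuous function of one variable whose upper second symmetric derivative is everywhere nonnegative is convex.
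\end{proof}

The second lemma is an elementary form of the stability of persistent homology \cite{CCGGO}.

\begin{Lemma}\label{LemMorse}
Let $H$ and $\tilde H$ be smooth functions on $\R^n$ and $\R^m$ with only nondegenerate critical points, such that $\{H\le3\}$ and $\{\tilde H\le3\}$ are compact. Let $0<\sigma\le1$. Suppose that for all $\tau\le1$ the inclusion $\{H\le\tau-\sigma\}\subset\{H\le\tau+\sigma\}$ factors, up to homotopy, through $\{\tilde H\le\tau\}$. Suppose the same with $H$ and $\tilde H$ exchanged. Then
\[
\int_0^1\big|\chi(\{H\le\tau\})-\chi(\{\tilde H\le\tau\})\big|\,\dd\tau\le C\sigma\nu,
\]
where $\nu$ is the total number of critical points of $H$ and $\tilde H$ with values at most $2$, and $C=C(n,m)$.
\end{Lemma}

\begin{proof}
Let $\nu(\tau)$ be the number of critical points of the two functions with values in $[\tau-\sigma,\tau+\sigma]$. Let $b_j$ denote the rational Betti numbers. We may assume that $\tau$ and $\tau\pm\sigma$ are regular values. The map induced by the inclusion in the $j$th homology has rank at most $b_j(\{\tilde H\le\tau\})$. By Morse theory, its kernel has dimension at most $\nu(\tau)$. Hence
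\[
b_j(\{H\le\tau\})\le b_j(\{H\le\tau-\sigma\})+\nu(\tau)\le b_j(\{\tilde H\le\tau\})+2\nu(\tau).
\]
By symmetry, the Euler characteristics differ by at most $C\nu(\tau)$. Finally, $\int_0^1\nu(\tau)\,\dd\tau\le2\sigma\nu$.
\end{proof}

\end{document}
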